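\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\usepackage{mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ein}{\operatorname{Ein}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\KK}{\operatorname{KK}}
\newcommand{\gm}{\mathfrak{g}}
\newcommand{\Gm}{\mathfrak{G}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Nonlinear stability of spontaneous compactification]{Nonlinear stability of spontaneous compactification and the emergence of Yang--Mills fields}
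\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For any K\"ahler--Einstein Fano manifold $K$ of suitable size, the product of the $4$-dimensional de Sitter space-time with $K$ solves the Einstein--Maxwell equations with a cosmological constant. We show that, if the complex structure of $K$ is infinitesimally rigid and if $K$ is smaller than an explicit threshold, this solution is nonlinearly stable, without any symmetry assumption. Beyond the threshold it is linearly unstable. The perturbed solutions converge exponentially to the Kaluza--Klein ansatz, and a non-Abelian connection appears in the limit. Conversely, every asymptotically de Sitter solution of the corresponding Einstein--Yang--Mills system is the asymptotic form of a future stable Einstein--Maxwell solution. For $K=\mathbb{C}P^2\times\mathbb{C}P^1$ the gauge algebra is that of the Standard Model.
\end{abstract}

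\maketitle

\tableofcontents

\section{Introduction}
\subsection{Motivations}
Kaluza--Klein theories obtain gauge fields from the geometry of extra dimensions \cite{kerner}. They rest on an ansatz: the universe is a bundle over a $4$-dimensional space-time, its fibers are copies of one small compact manifold, and parallel transport between fibers is isometric. F.~H\'elein asked in \cite{helein} whether this ansatz can be a consequence of the dynamics. He added Lagrange multipliers to the Palatini action and derived the ansatz, together with the Einstein--Yang--Mills system, for compact simply connected structure groups. This approach is developed in \cite{helein2,helein3,helein4}. A factor $U(1)$ requires supplementary hypotheses there.

Here we ask the same question for a theory without multipliers, whose Cauchy problem is well posed for data with no symmetry. In such a theory the ansatz cannot hold for all solutions, but it can be an \emph{attractor}.

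Natural candidates have been known for a long time under the name of \emph{spontaneous compactifications} \cite{cs,fr}. The simplest ones solve the Einstein--Maxwell equations, the fiber being supported by a magnetic field. They are due to Randjbar-Daemi, Salam and Strathdee \cite{rss} for the fiber $S^2$, and to Watamura \cite{watamura} for $\mathbb{C}P^2\times\mathbb{C}P^1$. Products of a de Sitter space-time with spheres, and some other products, have been studied at the linear level \cite{bdm,bd} and numerically \cite{cej}.

Much less is known about the nonlinear stability of extra dimensions, which Penrose \cite{penrose} called into question. For Ricci flat fibers there are theorems for perturbations which are already invariant along a torus \cite{wyatt,bfk}, for general perturbations of $\mathbb{R}^{1,3}\times S^1$ \cite{hsw}, and for fibers of special holonomy when there are at least nine large space dimensions \cite{abwy}. The isometry algebra of a compact Ricci flat fiber is Abelian. On the other hand, the stability theorems for de Sitter space-time \cite{friedrich,ringstrom} use the expansion of all space directions.\\

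In the following we prove the nonlinear stability of a large class of spontaneous compactifications, and we show that the field equations drive the solutions to the Kaluza--Klein ansatz. To our knowledge this is the first nonlinear stability theorem for a compactification to $3+1$ dimensions whose fiber has a non-Abelian isometry algebra.

\subsection{The main results}
The fields are a Lorentzian metric $g$ and a closed $2$-form $F$ on a manifold of dimension $4+n$. We set $|F|^2=F_{IJ}F^{IJ}$, $(F\circ F)_{IJ}=F_{IL}F_J{}^L$ and $(\dv F)_J=\nabla^IF_{IJ}$. The action is $\int(\mathrm{R}(g)-2\Lambda-\frac12|F|^2)\,dv_g$, and its Euler--Lagrange equations are
\begin{equation}\label{EM}
\Ric(g)=F\circ F+\frac{2\Lambda-\frac12|F|^2}{n+2}\,g,\qquad \dv F=0.
\end{equation}
Let $(K,g_K,\omega)$ be a compact connected K\"ahler manifold of real dimension $n\geq2$ and let $b>0$. We assume that:
\begin{enumerate}
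\item[(i)] $\Ric(g_K)=(b^2+3)g_K$ and $\Lambda=\frac32(n+2)+\frac14nb^2$;
\item[(ii)] $H^1(K,T^{1,0}K)=0$;
\item[(iii)] $b^2>\frac32(n+2)$.
\end{enumerate}
Hypothesis (i) says that $dS_4\times K$, with $F=b\omega$, solves (\ref{EM}). Here $dS_4$ is the de Sitter space-time with $\Ric=3g$, so that the unit of length is the Hubble radius.

Let $\gm$ be the space of pairs $(\xi,\chi)$, where $\xi$ is a Killing field of $K$ and $\chi$ is a function such that $b\,\iota_\xi\omega+d\chi=0$. It is a Lie algebra for the bracket $[(\xi,\chi),(\xi',\chi')]=-([\xi,\xi'],\xi\chi')$. Killing fields of $K$ preserve $\omega$ and $b_1(K)=0$, hence $\gm\simeq\mathfrak{isom}(K)\oplus\mathfrak{u}(1)$. We endow $\gm$ with the invariant scalar product
\begin{equation}\label{k}
\mathsf{k}\big((\xi,\chi),(\xi',\chi')\big)=\av{\tfrac12g_K(\xi,\xi')+\chi\chi'},
\end{equation}
where $\av{\cdot}$ is the mean value on $K$. Let $\Gm$ be a compact connected group with Lie algebra $\gm$ which acts accordingly on $K$, for example $\mathrm{Isom}_0(K)\times U(1)$.

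Given a Lorentzian $4$-manifold $(\X,g_\X)$ and a connection $A$ on a principal $\Gm$-bundle over $\X$, the \emph{Kaluza--Klein ansatz} $\KK(g_\X,A)$ is a pair of fields on the associated bundle with fiber $K$. In a local trivialization, where $A=(\xi_A,\chi_A)$, it reads
\begin{equation}\label{ansatz}
g=g_\X+g_K(dy+\xi_A,dy+\xi_A),\qquad F=F[A]:=b\omega+d\chi_A .
\end{equation}
Denote by $\Phi=(\xi_\Phi,\chi_\Phi)$ the curvature of $A$. The form $F[A]$ equals $b\omega$ on vertical vectors and $\chi_\Phi$ on horizontal vectors, and it has no mixed component. It is therefore globally defined (it is the coupling form of \cite{sternberg}).

Throughout the paper $\Sigma$ is a closed $3$-manifold, $\mathcal{P}\to\Sigma$ is a principal $\Gm$-bundle and $\Z:=\mathcal{P}\times_\Gm K$. All fields are smooth. The notation $O(e^{-\kappa t})$ refers to a fixed product metric on $\mathbb{R}\times\Z$ and includes the same bound for all derivatives.

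\begin{theorem}\label{th1}
Assume (i), (ii), (iii). Let $\bar\gamma$ be a Riemannian metric on $\Sigma$, let $\bar A$ be a connection on $\mathcal{P}$ and set $(\bar g,\bar F):=\KK(-dt^2+e^{2t}\bar\gamma,\bar A)$. There exist $N\in\mathbb{N}$ and $\varepsilon,\kappa>0$ with the following property. Let $e^{-T}\leq\varepsilon$, and consider Cauchy data for (\ref{EM}) on $\Z$ which satisfy the constraint equations and are $\varepsilon$-close in $H^N$ to $(\bar g,\bar F)$ at time $T$ (see \S\ref{frames}).

Then these data have a future development $(g,F)$ on $[T,\infty)\times\Z$ which is future causally geodesically complete. Moreover there exist a Riemannian metric $\gamma$ on $\Sigma$ and a connection $A$ on $\mathcal{P}$ such that, up to errors $O(e^{-\kappa t})$:
\begin{enumerate}
\item the metric induced by $g$ on each fiber is $g_K$;
\item the distribution $g$-orthogonal to the fibers is the horizontal distribution of $A$, and $F=F[A]$;
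\item the restriction of $g$ to this distribution has the same components as $-dt^2+e^{2t}\gamma$ in the basis $(dt,e^tdx^i)$, where the $x^i$ are coordinates on $\Sigma$.
\end{enumerate}
\end{theorem}

The initial fibers need not have any Killing field, and parallel transport between them need not be isometric. The reduction of the structure group from the diffeomorphisms of $K$ to $\Gm$ is produced by the evolution. The mechanism is also local, so that no global fibration has to be assumed.

\begin{corollary}\label{cor}
Assume (i), (ii), (iii).
\begin{enumerate}
\item[(a)] Cauchy data on $S^3\times K$ which are close enough to those of $dS_4\times K$, with $F$ in the same cohomology class, have a causally geodesically complete development. It satisfies (1), (2), (3) in both time directions.
\item[(b)] Let $B_R\subset\mathbb{R}^3$ be the ball of radius $R>2$. Suppose that Cauchy data on an arbitrary manifold contain a region where they are close enough to those of $(-dt^2+e^{2t}dx^2+g_K,b\omega)$ on $\{0\}\times B_R\times K$. Then their maximal development contains a region $[0,\infty)\times B_{R-2}\times K$ on which (1), (2), (3) hold.
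\end{enumerate}
\end{corollary}

Our second result concerns the Einstein--Yang--Mills system
\begin{equation}\label{EYM}
\left\{\begin{array}{ccl}
\Ein(g_\X)_{\mu\nu}+3(g_\X)_{\mu\nu}&=&\mathsf{k}(\Phi_{\mu\rho},\Phi_\nu{}^\rho)-\frac14\mathsf{k}(\Phi_{\rho\sigma},\Phi^{\rho\sigma})(g_\X)_{\mu\nu},\\
d_A^*\Phi&=&0.
\end{array}\right.
\end{equation}
Set $\tau:=e^{-t}$. We call $(g_\X,A)$ \emph{asymptotically de Sitter} if $\X=[T_0,\infty)\times\Sigma$, $g_\X=-dt^2+e^{2t}\gamma_\tau$ and $A=A_\tau$, where the metrics $\gamma_\tau$ on $\Sigma$ and the connections $A_\tau$ on $\mathcal{P}$ are smooth in $\tau$ up to $\tau=0$. This is the normal form of solutions with a smooth conformal infinity, such as those of Friedrich \cite{friedrich}. No smallness is required.

\begin{theorem}\label{th2}
Assume (i), (ii), (iii), and let $(g_\X,A)$ be an asymptotically de Sitter solution of (\ref{EYM}). Set $(\bar g,\bar F):=\KK(g_\X,A)$. For $T$ large there is a solution $(\bar g+h,\bar F+da)$ of (\ref{EM}) on $[T,\infty)\times\Z$ such that:
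\begin{enumerate}
\item the components of $(h,a)$ in the orthonormal frames of \S\ref{frames} are $O(e^{-4t})$;
\item the components $\av{\tilde h_{\mu\nu}}$ and $V_\mu$ of \S\ref{frames}, which correct the $4$-dimensional metric and the connection, are $O(e^{-5t})$;
\item Theorem \ref{th1} applies, at a late time, to this solution and to its small perturbations.
\end{enumerate}
Moreover every metric $\gamma$ on $\Sigma$ and every connection on $\mathcal{P}$ occur together as the limit, in the sense of Theorem \ref{th1}, of a solution of (\ref{EM}).
\end{theorem}

The Yang--Mills energy-momentum tensor is of order $e^{-4t}$. Hence (2) is accurate enough to contain the reaction of the gauge field on gravity.

\subsubsection{About Hypotheses (ii) and (iii)}
Any K\"ahler--Einstein Fano manifold can be rescaled so as to satisfy (i) and (iii). The number $b$ may be arbitrarily large, and $\mathrm{diam}\,K\leq\pi\sqrt{n-1}/b$ by Myers' theorem. The fibers can thus be as small as one wishes compared with the Hubble radius, at the price of adjusting $\Lambda$ to the magnetic flux. If $b^2<\frac32(n+2)$ the volume of the fiber is linearly unstable (\S\ref{fiber}), as is known for $S^2$ \cite{bdm}.

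Hypothesis (ii) holds for all generalized flag manifolds by a theorem of Bott \cite{bott}, and these carry invariant K\"ahler--Einstein metrics. Full flag manifolds give every compact Lie algebra $\gm$ which is non-Abelian with a one-dimensional center. The choice $K=\mathbb{C}P^2\times\mathbb{C}P^1$ gives $\gm=\mathfrak{su}(3)\oplus\mathfrak{su}(2)\oplus\mathfrak{u}(1)$ in dimension $10$.

\subsubsection{Remark}
In contrast with \cite{helein}, the ansatz is reached asymptotically, and for an open set of solutions. We do not claim that all the solutions of Theorem \ref{th1} follow (\ref{EYM}) with the accuracy of Theorem \ref{th2}. In general the massive modes carry energy and charge.

\subsection{Outline of the proof}
We reduce (\ref{EM}) to a system of quasilinear wave equations. Each derivative along $\Sigma$ comes with a factor $e^{-t}$, so the late time behavior is governed by a damped wave equation on $\mathbb{R}\times K$. Since $K$ does not expand, the signs of infinitely many squared masses have to be controlled.

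\emph{A sum of squares}: in a suitable gauge the mass operator is self-adjoint for a positive definite scalar product, and K\"ahler identities bound its quadratic form from below by a sum of squares (Lemma \ref{squares}). No knowledge of the spectrum of $K$ is needed.

Finitely many modes which do not decay are due to the choice of gauge. We remove them by the gauge source and damping terms used for de Sitter space-time by Ringstr\"om \cite{ringstrom} (see also \cite{hv}), which we apply only to suitable mean values on the fibers. The massive modes are then unaffected.

High Sobolev norms grow at a rate which does not depend on their order, and low norms decay. Interpolation between the two gives global existence. A parity argument then isolates the mode $e^{-t}$, whose coefficient is the connection. For Theorem \ref{th2} we solve the same system backwards from $t=\infty$. The only obstruction to the gauge condition is a mean value on the fibers, and it vanishes by (\ref{EYM}).

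\section{Notations and description of the reduced equations}
\subsection{Intrinsic setting}
We identify vectors and $1$-forms by the metric. We denote by $\Delta=-\nabla^I\nabla_I+\cdots$ the Lichnerowicz Laplacian, which is the Hodge Laplacian on forms. Set $(Fa)_I:=F_I{}^Ja_J$. To a pair $(g,F)$ we associate
\begin{align*}
\sE(g,F)&:=\Big(2\Ric-2F\circ F-\frac{4\Lambda-|F|^2}{n+2}g,\ -\dv F\Big),\\
\sG(\zeta,\chi)&:=(L_\zeta g,\ \iota_\zeta F+d\chi),\\
\sB(h,a)&:=(\dv h-\tfrac12d\tr h-2Fa,\ \dv a).
\end{align*}
Thus (\ref{EM}) reads $\sE=0$, and $\sG$ is the infinitesimal action of the gauge symmetries. The Bianchi identities and $dF=0$ give $\sB\sE=0$ for every $(g,F)$. Moreover
\begin{equation}\label{BG}
-\sB\sG(\zeta,\chi)=\big(\Delta\zeta-2\Ric(\zeta)+2F(\iota_\zeta F+d\chi),\ d^*(\iota_\zeta F+d\chi)\big).
\end{equation}

\subsection{Introducing frames and using indices}\label{frames}
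A \emph{background} is a pair $(\bar g,\bar F)=\KK(g_\X,A)$ with $(g_\X,A)$ asymptotically de Sitter. It need not solve (\ref{EM}). The \emph{model} is the solution $(-dt^2+e^{2t}dx^2+g_K,b\omega)$ on $\mathbb{R}\times\mathbb{R}^3\times K$.

We use $\bar g$-orthonormal coframes $e^0=dt$, $e^i=e^t\vartheta^i$ and $e^p$. Here $(\vartheta^i)$ is a $\gamma_\tau$-orthonormal coframe of $\Sigma$, and the $e^p$ vanish on horizontal vectors. Both depend smoothly on $\tau$. The indices $i,j$ run from $1$ to $3$ and the indices $\mu,\nu$ from $0$ to $3$. The indices $p,q,r$ are vertical and capital indices take all values.

We write $g=\bar g+h$ and $F=\bar F+da$. The components of $(h,a)$ in these frames form a $t$-dependent section $U$ of a fixed Euclidean vector bundle over $\Z$. With $\theta:=h_p{}^p$, we split $U$ into
\[
\tilde h_{\mu\nu}:=h_{\mu\nu}+\tfrac12\theta\,\bar g_{\mu\nu},\qquad V_\mu:=(h_{\mu p},a_\mu),\qquad S:=(h_{pq},a_p).
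\]
Each $V_\mu$ consists of a vertical vector field and a function. We denote by $\Pi_\gm$ the orthogonal projection of such pairs onto $\gm$, on each fiber, for the scalar product (\ref{k}). We denote by $\Pi_0U$ the section whose only nonzero components are the mean values $\av{\tilde h_{ij}}$.

Let $\nabla^v$ be the Levi-Civita connection of the fibers. Let $\nabla^h$ be the derivative along horizontal lifts of vectors of $\Sigma$, defined by $A_\tau$ and by the Levi-Civita connection of $\gamma_\tau$. It commutes with $\nabla^v$, $\av{\cdot}$ and $\Pi_\gm$, because $\Gm$ acts by isometries. We set
\[
D=(D_0,D_i,D_p):=(\partial_t,\ \tau\nabla^h_i,\ \nabla^v_p),\qquad\|\cdot\|_k:=\|\cdot\|_{H^k(\Z)}.
\]
Cauchy data consist of the first and second fundamental forms and of the magnetic and electric fields. They are \emph{$\varepsilon$-close in $H^N$} to $(\bar g,\bar F)$ at time $T$ if they are induced on $\{t=T\}$ by a pair $(\bar g+h,\bar F+da)$ with $\|U\|_{N+1}+\|\partial_tU\|_N\leq\varepsilon$ at $t=T$.

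\subsection{The reduced equations}
Let $\Gamma$ and $\bar\Gamma$ be the Levi-Civita connections of $g$ and $\bar g$. Let $\hat\nabla$ be the connection with $\hat\Gamma^0_{ij}=\bar\Gamma^0_{ij}+\av{h_{ij}}$ and whose other coefficients are those of $\bar\Gamma$. Our gauge condition is the vanishing of $\Upsilon(U)=(\zeta,\upsilon)$, where
\begin{align*}
\zeta&:=g_{LM}g^{IJ}(\Gamma-\hat\Gamma)^M_{IJ}\,e^L-2\bar Fa+\tfrac32\av{\theta}e^0+2\av{h_{0i}}e^i,\\
\upsilon&:=g^{IJ}\hat\nabla_Ia_J ,
\end{align*}
the index in $\bar Fa$ being raised with $\bar g$. Let $\sC(\zeta,\upsilon)$ be the section whose only nonzero components are
\[
\tilde h_{00}=4\av{\zeta_0},\qquad\tilde h_{0i}=4\av{\zeta_i},\qquad V_0=2\Pi_\gm(\zeta_p,\upsilon).
\]
The \emph{reduced equations} are
\begin{equation}\label{red}
\sR(U):=\sE(g,F)-(\sG+\sC)\Upsilon(U)=0,
\end{equation}
where $\sG$ is that of $(g,F)$. Note that $\Upsilon(0)=0$. Compared with the usual wave and Lorenz gauges, $\Upsilon$ is modified only by terms of order zero. Hence, as usual,
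\begin{equation}\label{form}
\sR(U)=-g^{IJ}D_ID_JU+\hbox{terms depending on }(\tau,U,DU).
\end{equation}
The last terms are built from smooth functions and from the projections $\av{\cdot}$ and $\Pi_\gm$. These projections are bounded on all the spaces $H^k$ and $C^k$. So the standard energy method gives local existence, uniqueness and continuation for (\ref{red}).

\begin{lemma}\label{gauge}
Cauchy data which are $\varepsilon$-close to $(\bar g,\bar F)$, with $\varepsilon$ small and $N$ large, are induced by a pair $(U,\partial_tU)$ of size at most $C\varepsilon$ such that $\Upsilon=0$ at $t=T$. If the data satisfy the constraint equations, the corresponding solution of (\ref{red}) solves (\ref{EM}).
\end{lemma}
\begin{proof}
The derivatives $\partial_th_{0I}$ and $\partial_ta_0$ do not enter the Cauchy data, and the equation $\Upsilon=0$ can be solved for them. Next, (\ref{red}) and $\sB\sE=0$ imply
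\begin{equation}\label{prop}
\sB(\sG+\sC)\Upsilon=0.
\end{equation}
By (\ref{BG}) this is a linear homogeneous wave system, with first order terms which are nonlocal only along the fibers. At $t=T$ we have $\Upsilon=0$, so $\sE=\sG\Upsilon$ there, and the constraint equations give $\partial_t\Upsilon=0$ in the usual way. The energy estimate for (\ref{prop}) yields $\Upsilon=0$.
\end{proof}

\subsection{Useful relations}
Let $\sR_0$ be the reduced operator of the model, restricted to fields which do not depend on $x$. It involves only $\partial_t$ and vertical operations, so we may apply it fiber by fiber over any background. In our frames, the connection coefficients of $\bar g$ and the components of $\bar F$ are smooth in $\tau$. At $\tau=0$ they are those of the model. Hence
\begin{equation}\label{R01}
\sR(U)=\sR_0(U)+\tau\sR_1(U),
\end{equation}
where $\sR_1$ depends smoothly on $\tau$, $U$, $DU$ and on the first horizontal derivatives of $U$ and $DU$.

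\begin{lemma}\label{covariance}
The operator $\sR_0$ commutes with the action of $GL(3,\mathbb{R})$ on $(g,a)$ by linear changes of the variable $x$. If $U=\Pi_0U$ is independent of $t$ and $x$, then $\sE$, $\Upsilon$ and $\sR_0$ vanish at $U$.
\end{lemma}
\begin{proof}
In the coordinates $(t,x)$ of the model, the nonzero symbols of $\hat\nabla$ are $\hat\Gamma^0_{ij}=\av{g_{ij}}$, $\hat\Gamma^i_{0j}=\hat\Gamma^i_{j0}=\delta^i_j$ and those of $K$. Neither these nor the other terms of $\Upsilon$ and $\sC$ refer to the Euclidean metric of $\mathbb{R}^3$. This proves the first assertion. The fields in the second assertion are the images of $U=0$ under $GL(3,\mathbb{R})$.
\end{proof}

\section{The linearized equations}
In this section we linearize at the model, for which we write $(g,F)$. We set $\lambda:=b^2+3$. Norms and scalar products $(\cdot,\cdot)$ are those of $L^2(K)$, with full contraction of indices.

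\subsection{Splitting of the equations}
Let $\zeta^0:=\dv h-\frac12d\tr h$. The variation of $2\Ric$ is $\Delta h+L_{\zeta^0}g$. Since $F$ is parallel, the variation of $-(\dv F)_I$ is
\[
(\Delta a+d\dv a+\iota_{\zeta^0}F)_I+F^{JL}\nabla_Jh_{LI}.
\]
The variation of $|F|^2$ is $\varsigma:=4F^{pq}\nabla_pa_q-2b^2\theta$. Denote by $\sE'$ the linearization of $\sE$. The two components of $(\sE'-\sG\sB)(h,a)$ are then
\begin{gather}
(\Delta-6)h_{IJ}+2F_I{}^L\nabla_La_J+2F_J{}^L\nabla_La_I+2F_I{}^LF_J{}^Mh_{LM}+\frac{\varsigma}{n+2}g_{IJ},\label{linh}\\
\Delta a_I+2(F\circ F)_I{}^Ja_J+F^{JL}\nabla_Jh_{LI}.\label{lina}
\end{gather}
The term $-2Fa$ in $\sB$ has cancelled the terms $F_J{}^L\nabla_Ia_L$, so that all first order derivatives are vertical. The vertical trace of (\ref{linh}) is
\begin{equation}\label{lintrace}
(\Delta-6)\theta-\frac{2\varsigma}{n+2}.
\end{equation}
Hence $\varsigma$ disappears from the equation for $\tilde h$. Writing $\Delta=\Delta_\X+\Delta_K$, we find that $\sE'-\sG\sB$ is block diagonal:
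\begin{equation}\label{blocks}
(\tilde h,V,S)\longmapsto\big((\Delta_\X+\Delta_K-6)\tilde h,\ (\Delta_\X+P_1)V,\ (\Delta_\X+P_0)S\big).
\end{equation}
Here $P_0$ is given by (\ref{linh}) and (\ref{lina}) with vertical indices and with $\Delta_K$ in place of $\Delta$, and
\[
P_1(\xi,\chi)=\big((\Delta_K-2\lambda)\xi+2F(\iota_\xi F+d\chi),\ d^*(\iota_\xi F+d\chi)\big).
\]

\subsection{Variations of the connection}
On a compact K\"ahler manifold one has $(\Delta\xi-2\Ric(\xi),\xi)\geq0$ for every vector field $\xi$, with equality exactly for holomorphic fields \cite[Chapter III]{kobayashi}. Hence
\begin{equation}\label{lich}
\Delta_K\geq2\lambda=2b^2+6\quad\hbox{on $1$-forms and on functions with zero mean.}
\end{equation}

\begin{lemma}\label{P1}
The operator $P_1$ is self-adjoint and nonnegative for the scalar product (\ref{k}). Its kernel is $\gm$.
\end{lemma}
\begin{proof}
For the squared norm $\|\xi\|^2+2\|\chi\|^2$, the operator $P_1$ is associated with the quadratic form $((\Delta_K-2\lambda)\xi,\xi)+2\|\iota_\xi F+d\chi\|^2$. This form vanishes exactly when $\xi$ is holomorphic and $b\,\iota_\xi\omega=-d\chi$. Such a field $\xi$ is Killing, and conversely Killing fields are holomorphic.
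\end{proof}

\subsection{Variations of the fiber}\label{fiber}
\begin{lemma}\label{squares}
The operator $P_0$ is self-adjoint for the squared norm $\|h\|^2+\frac12\|\theta\|^2+4\|a\|^2$. Under (ii) and (iii) all its eigenvalues are positive.
\end{lemma}
\begin{proof}
Write $h=h_++h_-$, where $h_\pm(J\cdot,J\cdot)=\pm h_\pm$, and set $(\delta_Jh)_r:=\omega^{pq}\nabla_ph_{qr}$. We pair (\ref{linh}) with $h$, (\ref{lintrace}) with $\frac12\theta$ and (\ref{lina}) with $4a$. The terms containing $\varsigma$ cancel, and the two remaining first order terms are adjoint to each other. The same holds for the pairing with a second field, so $P_0$ is symmetric. Its quadratic form is
\begin{align*}
Q={}&(\Delta_Kh_+,h_+)+(2b^2-6)\|h_+\|^2+((\Delta_K-2\lambda)h_-,h_-)+\tfrac12\|d\theta\|^2-3\|\theta\|^2\\
&+4(\Delta_Ka,a)+8b^2\|a\|^2+8b\,(a,\delta_Jh_++\delta_Jh_-).
\end{align*}
We use two classical identities on K\"ahler--Einstein manifolds (\cite{koiso}, \cite[Chapter 12]{besse}).

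First, $\alpha_{pr}:=\omega_p{}^q(h_+)_{qr}$ is a $2$-form, and $\Delta_K$ acts on $h_+$ as the Hodge Laplacian acts on $\alpha$. We have $d^*\alpha=-\delta_Jh_+$, and $|h_+|^2$ is twice the squared norm of $\alpha$ as a form. Hence
\[
(\Delta_Kh_+,h_+)\geq2\|\delta_Jh_+\|^2 .
\]
Second, $h_-=\phi+\bar\phi$, where $\phi$ is viewed as a $(0,1)$-form with values in $T^{1,0}K$, and $\Delta_K-2\lambda$ acts on $\phi$ as $2(\bar\partial\bar\partial^*+\bar\partial^*\bar\partial)$. Since $|\delta_Jh_-|^2=|\dv h_-|^2=2|\bar\partial^*\phi|^2$, we get
\[
((\Delta_K-2\lambda)h_-,h_-)=4\|\bar\partial\phi\|^2+2\|\delta_Jh_-\|^2 .
\]
Now we complete the squares and use $\theta^2\leq n|h_+|^2$:
\begin{align*}
Q\geq{}&2\|\delta_Jh_++2ba\|^2+2\|\delta_Jh_-+2ba\|^2+4\|\bar\partial\phi\|^2\\
&+4((\Delta_K-2b^2)a,a)+(2b^2-6-3n)\|h_+\|^2 .
\end{align*}
By (\ref{lich}) and (iii), $Q\geq0$, and $Q=0$ forces $a=0$ and $h_+=0$. In that case $\bar\partial\phi=\bar\partial^*\phi=0$, and $\phi=0$ by (ii).
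\end{proof}

The pair $(g_K,0)$ is an eigenvector of $P_0$ with eigenvalue $m^2=\frac{4b^2}{n+2}-6$. If $\ddot u+3\dot u+m^2u=0$, the field $h=u(t)(g_K-\frac n2g_\X)$ satisfies $\sB(h,0)=0$, and hence $\sE'(h,0)=0$. It can grow exponentially when $b^2<\frac32(n+2)$.

\subsection{Dependence on time}\label{time}
We now restrict to fields independent of $x$ and write $\partial$ for $\partial_t$. The connection of $dS_4$ is given by $\nabla_0e^\mu=0$, $\nabla_je^0=-e^j$ and $\nabla_je^i=-\delta^i_je^0$. The difference $\Delta_\X+\nabla^\mu\nabla_\mu$ equals $3$ on $1$-forms, $8$ on trace free symmetric tensors and $0$ on multiples of the metric. Write $\tilde h_{ij}=\psi\delta_{ij}+\tilde h^\circ_{ij}$ with $\tilde h^\circ$ trace free. One obtains $\Delta_\X=\partial^2+3\partial+c$, where
\[
c=0\hbox{ on }S,\ V_0,\ \tilde h_{00},\ \psi;\qquad c=2\hbox{ on }V_i,\ \tilde h_{0i};\qquad c=6\hbox{ on }\tilde h^\circ_{ij}.
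\]
The linearization of $\Upsilon$ is
\[
\Upsilon'U=\sB U+\big(3\av{\psi}e^0+2\av{\tilde h_{0i}}e^i,\ 0\big).
\]
Denote it by $(\zeta,\upsilon)$. Integration by parts on $K$ gives
\begin{equation}\label{meanups}
\begin{gathered}
\av{\zeta_0}=-\tfrac12(\partial+6)\av{\tilde h_{00}}-\tfrac32\partial\av{\psi},\qquad\av{\zeta_i}=-(\partial+2)\av{\tilde h_{0i}},\\
\Pi_\gm(\zeta_p,\upsilon)=-(\partial+3)\Pi_\gm V_0 .
\end{gathered}
\end{equation}
In the last formula $S$ does not contribute, because $\sG$ vanishes on $\gm$. Lastly, if $\eta=\eta_\mu(t)e^\mu$, the nonzero components of $\sG(\eta,0)$ are
\begin{equation}\label{meanG}
\tilde h_{00}=2\partial\eta_0,\qquad\psi=-2\eta_0,\qquad\tilde h_{0i}=(\partial-1)\eta_i .
\end{equation}
The linearization of $\sR_0$ is $L_0=(\sE'-\sG\sB)-\sG(\Upsilon'-\sB)-\sC\Upsilon'$. Substituting (\ref{blocks}), (\ref{meanups}) and (\ref{meanG}) we obtain the following.

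\begin{proposition}\label{L0}
The operator $L_0$ is block diagonal. It equals $(\partial+2)(\partial+3)$ on $\av{\tilde h_{00}}$, $\av{\tilde h_{0i}}$ and $\Pi_\gm V_0$. On the other components it equals $\partial^2+3\partial+P$, where $P$ is given by
\[
\begin{array}{c|c||c|c}
\av{\tilde h_{ij}}&0&V_0-\Pi_\gm V_0&P_1\\
\tilde h_{00}-\av{\tilde h_{00}},\ \psi-\av{\psi}&\Delta_K-6&V_i&P_1+2\\
\tilde h_{0i}-\av{\tilde h_{0i}}&\Delta_K-4&S&P_0\\
\tilde h^\circ_{ij}-\av{\tilde h^\circ_{ij}}&\Delta_K&&
\end{array}
\]
\end{proposition}

Call $\sigma\in\mathbb{C}$ a \emph{root} if $L_0$ has a nonzero solution proportional to $e^{\sigma t}$. By (\ref{lich}) and Lemmas \ref{P1} and \ref{squares}:
\begin{enumerate}
\item[(R1)] all roots satisfy $-3\leq\mathrm{Re}\,\sigma\leq0$. Apart from the simple root $0$ on the range of $\Pi_0$, they satisfy $\mathrm{Re}\,\sigma\leq-\kappa_0$ for some $\kappa_0>0$;
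\item[(R2)] on the components $\tilde h_{0i}$ and $V_i$, apart from the simple root $-1$ on $\Pi_\gm V_i$, they satisfy $\mathrm{Re}\,\sigma\leq-1-\kappa_0$.
\end{enumerate}
We shall also need the operator of (\ref{prop}) for the model.

\begin{lemma}\label{ghost}
Let $m\geq4$. If $(\zeta,\upsilon)$ is independent of $x$, proportional to $e^{-mt}$, nonzero and annihilated by $\sB(\sG+\sC)$, then $m=4$ and its only nonzero components are the $\av{\zeta_i}$.
\end{lemma}
\begin{proof}
By (\ref{BG}), $-\sB\sG$ equals $\partial^2+3\partial$ plus $\Delta_K-6$ on $\zeta_0$, plus $\Delta_K-4$ on $\zeta_i$, and plus $P_1$ on $(\zeta_p,\upsilon)$. The term $-\sB\sC$ adds $2(\partial+6)$ on $\av{\zeta_0}$, $4(\partial+4)$ on $\av{\zeta_i}$ and $2(\partial+3)$ on $\Pi_\gm(\zeta_p,\upsilon)$. On these three components the sum is respectively
\[
(\partial+2)(\partial+3),\qquad(\partial+3)(\partial+4),\qquad(\partial+2)(\partial+3).
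\]
On the others it is $\partial^2+3\partial$ plus a positive operator.
\end{proof}

\section{Global existence}
In this section and the next one the background is that of Theorem \ref{th1}. We set
\[
E_k:=\|U\|_k+\|DU\|_k,\qquad W:=(U-\Pi_0U,\,DU),\qquad s:=t-T .
\]

\begin{proposition}\label{global}
There exist $N$, $\varepsilon$ and $\kappa>0$ such that, if $e^{-T}\leq\varepsilon$ and $E_N(T)\leq\varepsilon$, the solution of (\ref{red}) exists for all $t\geq T$ and remains small in $C^1$. Moreover $U=U_\infty+O(e^{-\kappa t})$, where $U_\infty=\Pi_0U_\infty$ does not depend on $t$.
\end{proposition}
\begin{proof}
Fix an integer $k>\frac12(n+3)+2$ and $\kappa:=\frac12\min(\kappa_0,1)$. We work on a maximal interval on which
\begin{equation}\label{boot}
E_k\leq\sqrt\varepsilon,\qquad\|W\|_k\leq\sqrt\varepsilon\,e^{-\kappa s}.
\end{equation}
All constants below are independent of $T$ and $\varepsilon$. After division by $-g^{00}$, equation (\ref{red}) reads
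\begin{equation}\label{wave}
\partial_t^2U-\sum_{(I,J)\neq(0,0)}c^{IJ}(U)D_ID_JU=\sN(\tau,U,DU).
\end{equation}
We order the derivatives so that a horizontal one, if any, stands on the left, and otherwise a vertical one. Commutators are absorbed in $\sN$. The equation has three properties:
\begin{enumerate}
\item[($\alpha$)] a second order term with an index $i$ has the form $\tau c(U)\nabla^hDU$;
\item[($\beta$)] in the other second order terms, $c^{IJ}(U)-c^{IJ}(0)$ vanishes when $W=0$;
\item[($\gamma$)] $\sN(0,U,DU)$ vanishes when $W=0$, by Lemma \ref{covariance}. It is thus linear in $W$ with smooth coefficients depending on $(U,DU)$, up to insertions of the projections.
\end{enumerate}

\emph{Step 1: growth of the high norms.} We claim that there is a constant $C_*$ such that, for \emph{all} even $N$,
\begin{equation}\label{high}
E_N(t)\leq C_N(E_N(T)+\varepsilon)e^{C_*s}.
\end{equation}
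Apply to (\ref{wave}) the elliptic operator $\mathsf{H}:=(1+\nabla^{h*}\nabla^h+\nabla^{v*}\nabla^v)^{N/2}$. It commutes with $\partial_t^2+\tau^2\nabla^{h*}\nabla^h+\nabla^{v*}\nabla^v$, which is the left hand side of (\ref{wave}) for the coefficients $c^{IJ}(0)$. Define
\[
\hat E_N^2:=\int_\Z|\mathsf{H}U|^2+|\partial_t\mathsf{H}U|^2+\sum_{I,J\neq0}c^{IJ}(U)\,D_I\mathsf{H}U\cdot D_J\mathsf{H}U .
\]
Then $\hat E_N$ is equivalent to $E_N$. We use the Moser inequalities, in particular
\[
\|\mathsf{H}(uv)-u\mathsf{H}v\|_0\leq C_N(\|u\|_{C^1}\|v\|_{N-1}+\|u\|_N\|v\|_{C^0}).
\]
By ($\alpha$) and ($\beta$), the commutators of $\mathsf{H}$ with the second order terms are bounded in $L^2$ by $C_N(\tau+\|W\|_k)E_N$.

The commutators of $\mathsf{H}$ with $\nabla^v$ and with the projections have order at most $N-1$. Its commutator with $D_i$ is $\tau$ times an operator of order $N$. Hence ($\gamma$) gives
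\[
\|\mathsf{H}\sN\|_0\leq C\hat E_N+C_NE_{N-1}+C_N(\tau+\|W\|_k)E_N+C_N\tau .
\]
The first term comes from $\mathsf{H}$ falling entirely on the factor $W$. Its constant $C$ is a bound for undifferentiated coefficients, so it does not depend on $N$. The constant in the basic energy inequality for the left hand side of (\ref{wave}) does not depend on $N$ either. By interpolation, $C_NE_{N-1}\leq\hat E_N+C_N'\hat E_0$. Thus
\[
\frac{d}{dt}\hat E_N\leq\big(C+C_N(\tau+\|W\|_k)\big)\hat E_N+C_N(\hat E_0+\tau).
\]
Now $\tau\leq\varepsilon e^{-s}$, and the integral of $\tau+\|W\|_k$ is bounded by (\ref{boot}). Gronwall's lemma, applied first for $N=0$, gives (\ref{high}).

\emph{Step 2: decay of the low norms.} Choose $N$ even with $(C_*+\kappa)/(N-k)\leq\kappa$. Interpolating between (\ref{boot}) and (\ref{high}) we get
\begin{equation}\label{interp}
E_{k+1}\leq C\sqrt\varepsilon\,e^{\kappa s},\qquad\|W\|_{k+1}\leq C\sqrt\varepsilon .
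\end{equation}
Write (\ref{wave}) as $L_0U=f$. Then
\[
\|f\|_k\leq C\tau(1+E_{k+1})+C\|W\|_k\|W\|_{k+1}+CE_k\|W\|_k .
\]
The first term bounds $\tau\sR_1$ in (\ref{R01}). The second bounds the nonlinear second order terms of $\sR_0$, by ($\beta$). The third bounds the nonlinear lower order terms of $\sR_0$, by ($\gamma$). Since $\kappa\leq\frac12$, (\ref{boot}) and (\ref{interp}) give $\|f\|_k\leq C\varepsilon e^{-\kappa s}$.

The operators $P$ of Proposition \ref{L0} are self-adjoint and elliptic on the fibers, and they commute with $\nabla^h$. We may therefore measure vertical regularity by powers of $1+P$ and expand in eigenfunctions. For an eigenvalue $\nu>0$, consider the solutions of $\ddot u+3\dot u+\nu u=0$. By (R1) the quantity $|\dot u|+\sqrt{1+\nu}\,|u|$ decays at least like $e^{-3\kappa s/2}$, uniformly in $\nu$. The same holds for $(\partial+2)(\partial+3)u=0$, and for $|\dot u|$ when $\nu=0$. Duhamel's formula gives
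\[
\|U-\Pi_0U\|_k+\|\partial_tU\|_k+\|\nabla^vU\|_k\leq C\varepsilon e^{-\kappa s}.
\]
Moreover $\|\tau\nabla^hU\|_k\leq C\tau E_{k+1}\leq C\varepsilon e^{-\kappa s}$, and $\|U\|_k\leq C\varepsilon$ by integration in time. For $\varepsilon$ small this improves (\ref{boot}). Hence the solution is global.

\emph{Step 3: higher derivatives.} Estimate (\ref{high}) now holds for all times and all even $N$, with the same $C_*$. By interpolation, $\|W\|_m\leq C_me^{-\kappa s/2}$ for all $m$. Equation (\ref{wave}) gives the same bound for the time derivatives of $W$. In particular $\Pi_0U$ converges exponentially in $C^\infty$. We conclude by renaming $\kappa$.
\end{proof}

\section{The fibration and its connection}
Proposition \ref{global} does not yet show that the horizontal distribution converges. Indeed the frame components $V_i$ are $e^{-t}$ times the coordinate components, so we have to determine $V_i$ up to $o(e^{-t})$. In this section $\kappa>0$ may decrease from line to line.

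\begin{lemma}\label{conn}
There is a $1$-form $A'$ on $\Sigma$ with values in the adjoint bundle of $\mathcal{P}$ such that $e^tV_i=A'_i+O(e^{-\kappa t})$.
\end{lemma}
\begin{proof}
Let $U_-:=(\tilde h_{0i},V_i)$. These are the components on which $-1\in GL(3,\mathbb{R})$ acts by a change of sign. By Lemma \ref{covariance}, $\sR_0(U)_-$ vanishes when $U_-=0$. By the same lemma, the linearization of $\sR_0$ at any constant field in the range of $\Pi_0$ is conjugate to $L_0$ by an element of $GL(3,\mathbb{R})$. On $U_-$ this element acts only on the index $i$, so it commutes with $L_0$. Hence $\sR_0(U)_--L_0U_-$ is a sum of terms containing both a factor $W$ and a factor $U_-$, possibly differentiated or projected.

Suppose that $U_-=O(e^{-\beta t})$ for some $\beta\in(0,1)$. By (\ref{R01}) and Proposition \ref{global},
\begin{equation}\label{odd}
L_0U_-=-\tau\sR_1(U_\infty)_-+O(e^{-(\beta+\kappa)t}),
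\end{equation}
where $\kappa$ does not depend on $\beta$. By (R2) and Duhamel's formula, $U_-=O(e^{-\beta't})$ for every $\beta'<\min(\beta+\kappa,1)$. After finitely many iterations, (\ref{odd}) holds with $\beta+\kappa>1$.

It remains to examine $\tau\sR_1(U_\infty)$, which equals $\sR(U_\infty)$. The field $U_\infty$ corresponds to the pair $\KK(-dt^2+e^{2t}\gamma,\bar A)$ for some metric $\gamma$ on $\Sigma$. For this pair $\sE=O(\tau^2)$, because the curvatures of $\gamma$ and $\bar A$ are $O(\tau^2)$ in our frames. Moreover $\Upsilon(U_\infty)=(\zeta,0)$, where $\zeta=O(\tau)$ is the pull-back of a $1$-form on $\X$. It follows that the components $V_i$ of $\sR(U_\infty)$ are $O(\tau^2)$. Thus
\[
(\partial_t^2+3\partial_t+2+P_1)V_i=O(e^{-(1+\kappa)t}).
\]
By (R2), $V_i-\Pi_\gm V_i=O(e^{-(1+\kappa)t})$. On $\Pi_\gm V_i$ the operator is $(\partial_t+1)(\partial_t+2)$, so $e^t\Pi_\gm V_i$ converges exponentially.
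\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Lemma \ref{gauge} and Proposition \ref{global} give a solution of (\ref{EM}) on $[T,\infty)\times\Z$. Since $U$ is small, the compact slices $\{t\}\times\Z$ are Cauchy hypersurfaces. Assertions (1) and (3) follow from $U=U_\infty+O(e^{-\kappa t})$.

Set $A:=\bar A+A'$. The $g$-orthogonal lift of a vector $v$ of $\X$ is its $\bar A$-horizontal lift $\bar v$, minus the vertical vector dual to $h(\bar v,\cdot)$ for the induced metric of the fiber. By Lemma \ref{conn} this vertical vector is $\xi_{A'(v)}+O(e^{-\kappa t})$ when $v$ is a coordinate vector. Likewise $a=\chi_{A'}+O(e^{-\kappa t})$, so $F=F[\bar A]+d\chi_{A'}+O(e^{-\kappa t})$. This is (2).

Lastly, in our frames the Hessian of $t$ for $g$ is $-e^{2t}\gamma+O(e^{-\kappa t})$. The frame components of the velocity of a future directed causal geodesic are bounded by $C\dot t$. Hence $\ddot t\leq Ce^{-\kappa t}\dot t^2$, that is, $d(\log\dot t)/dt\leq Ce^{-\kappa t}$. So $\dot t$ is bounded and the geodesic is future complete.
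\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) The metric of $dS_4$ is $-dt^2+\cosh^2t\,g_{S^3}$. At a large time $T$, the solution $dS_4\times K$ is $O(e^{-2T})$-close to the background with $\bar\gamma=\frac14g_{S^3}$ and $\bar A=0$. We use Cauchy stability on $[-T,T]$, and then Theorem \ref{th1} at both ends.

(b) The model is invariant under $(t,x)\mapsto(t+T,e^{-T}x)$. For $T$ large and fixed, this identifies $\{0\}\times B_R\times K$ with a part of $\{T\}\times(\mathbb{R}/\mathbb{Z})^3\times K$. We arrange $\Upsilon=0$ on this part and extend $(U,\partial_tU)$ with small norm, regardless of the constraints. Proposition \ref{global} and Lemma \ref{conn} use only (\ref{red}), so they apply.

In the original coordinates consider the region $\{t\geq0,\ |x|<R-2(1-e^{-t})\}\times K$. It is a union of fibers and its lateral boundary is spacelike. The energy estimate for (\ref{prop}) therefore gives $\Upsilon=0$ on it. This region is a globally hyperbolic development of the given piece of data, so it embeds in the maximal development.
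\end{proof}

\section{The Einstein--Yang--Mills equations}
We now prove Theorem \ref{th2}. The background is $(\bar g,\bar F)=\KK(g_\X,A)$, and $\sR(0)=\sE(\bar g,\bar F)$. In our frames $\Phi=O(\tau^2)$.

\begin{lemma}\label{error}
If $(g_\X,A)$ solves (\ref{EYM}), then $\sR(0)=O(\tau^4)$, and the components $\av{\tilde h_{\mu\nu}}$ and $V_\mu$ of $\sR(0)$ vanish.
\end{lemma}
\begin{proof}
The fibers are totally geodesic. The formulas of \cite{kerner} (see \cite[Chapter 9]{besse} for a general fiber) give
\begin{gather*}
\Ric(\bar g)_{\mu\nu}=\Ric(g_\X)_{\mu\nu}-\tfrac12g_K(\xi_{\Phi_{\mu\rho}},\xi_{\Phi_\nu{}^\rho}),\\
\Ric(\bar g)_{pq}=\lambda(g_K)_{pq}+\tfrac14(\xi_{\Phi_{\mu\nu}})_p(\xi_{\Phi^{\mu\nu}})_q ,
\end{gather*}
and $\Ric(\bar g)_{\mu p}$ is linear in $d_A^*\Phi$. The form $\bar F$ has the components $b\omega_{pq}$ and $\chi_{\Phi_{\mu\nu}}$. So $(\dv\bar F)_\mu$ is linear in $d_A^*\Phi$, and $(\dv\bar F)_p$ is a multiple of $\chi_{\Phi^{\mu\nu}}(\xi_{\Phi_{\mu\nu}})_p$. Hence the components $V_\mu$ of $\sR(0)$ vanish, and by (\ref{EYM}) the other ones are quadratic in $\Phi$.

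Let $\mathsf{q}$ be the bilinear form in (\ref{k}) before the mean value is taken. By (i) we have $\Lambda-\frac12n\lambda+\frac14nb^2=3$. The horizontal part of $\Ein(\bar g)+\Lambda\bar g-\bar F\circ\bar F+\frac14|\bar F|^2\bar g$ is therefore
\[
\Ein(g_\X)_{\mu\nu}+3(g_\X)_{\mu\nu}-\mathsf{q}(\Phi_{\mu\rho},\Phi_\nu{}^\rho)+\tfrac14\mathsf{q}(\Phi_{\rho\sigma},\Phi^{\rho\sigma})(g_\X)_{\mu\nu}.
\]
Its mean value vanishes by (\ref{EYM}). On the other hand this tensor equals $\frac12(\tilde h-\frac12(\tr\tilde h)g_\X)$, where $\tilde h$ is the corresponding component of $\sR(0)$. Hence $\av{\tilde h}=0$.
\end{proof}

\emph{A formal solution.} If $U=O(\tau)$ is smooth in $\tau$, $m\geq4$ and $U_m$ is a section over $\Z$, then by (\ref{R01})
\[
\sR(U+\tau^mU_m)=\sR(U)+L_0(\tau^mU_m)+O(\tau^{m+1}).
\]
By Proposition \ref{L0}, the operator $U_m\mapsto\tau^{-m}L_0(\tau^mU_m)$ has the blocks $(m-2)(m-3)$ and $m(m-3)+P$. It is thus invertible on smooth sections. Starting from Lemma \ref{error}, we find by induction a formal solution $\sum_{m\geq4}\tau^mU_m$ of (\ref{red}). The components $\av{\tilde h_{\mu\nu}}$ and $V_\mu$ of $U_4$ vanish, since $L_0$ is block diagonal. Borel's lemma provides a section $U^\sharp$, smooth in $\tau$, with this Taylor series. Then $\sR(U^\sharp)=O(\tau^m)$ for all $m$.

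\emph{An exact solution.} For $T'$ large, let $U$ be the solution of (\ref{red}) which has the same Cauchy data as $U^\sharp$ at $t=T'$. Let $e_N$ be the square root of the wave energy of order $N$ of $U-U^\sharp$. Fix an even $k>\frac12(n+3)+2$. As long as $e_k$ is small, (\ref{form}) and the Moser inequalities give
\[
\Big|\frac{d}{dt}e_N\Big|\leq C_Ne_N+C_{N,m}e^{-mt}\qquad\hbox{for all }N,m.
\]
For $m>C_N$, backward integration from $e_N(T')=0$ yields $e_N(t)\leq C'_{N,m}e^{-mt}$, uniformly in $T'$. The case $N=k$ shows that $U$ exists on $[T,T']$ for some $T$ independent of $T'$. We let $T'\to\infty$ and extract a convergent subsequence. The limit is a solution $U$ of (\ref{red}) on $[T,\infty)\times\Z$ with $U-U^\sharp=O(\tau^m)$ for all $m$.

\emph{The gauge condition.} The field $\Upsilon=\Upsilon(U)$ is smooth in $\tau$, is $O(\tau^4)$ and solves (\ref{prop}). Suppose that its Taylor series has a first nonzero term $\tau^m\Upsilon_m$. On each fiber this term is annihilated by the operator $\sB(\sG+\sC)$ of the model. By Lemma \ref{ghost}, $m=4$ and only the components $\av{\zeta_i}$ of $\Upsilon_4$ can be nonzero. But by (\ref{meanups}) they are twice the components $\av{\tilde h_{0i}}$ of $U_4$, which vanish. This is a contradiction.

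Hence $\Upsilon=O(\tau^m)$ for all $m$. By the energy estimate for (\ref{prop}), the energy of $\Upsilon$ at time $t$ is at most $e^{C(t'-t)}$ times its energy at any later time $t'$. Letting $t'\to\infty$ we get $\Upsilon=0$. So $(\bar g+h,\bar F+da)$ solves (\ref{EM}), and (1) and (2) of Theorem \ref{th2} hold.

We have $F[A_\tau]-F[A_0]=d\chi_{A_\tau-A_0}$. At time $t$ our solution is therefore $O(e^{-t})$-close, in every $H^N$, to $\KK(-dt^2+e^{2t}\gamma_0,A_0)$. This proves (3).

\emph{Arbitrary limits.} Apart from (2), the construction used only two facts: $\sR(0)=O(\tau^4)$, and its components $\av{\tilde h_{0i}}$ are $O(\tau^5)$. By the proof of Lemma \ref{error}, it suffices for this that (\ref{EYM}) hold modulo $O(\tau^4)$ in our frames, and that the $(0,i)$ components of its first equation hold modulo $O(\tau^5)$. Given any metric $\gamma$ on $\Sigma$ and any connection $A$ on $\mathcal{P}$, with curvature $\Phi$, set
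\[
\gamma_\tau:=\gamma+\tau^2\big(\Ric(\gamma)-\tfrac14\mathrm{R}(\gamma)\gamma\big),\qquad A_\tau:=A-\tfrac12\tau^2d_A^*\Phi .
\]
The first formula is the beginning of the Fefferman--Graham expansion \cite{fg}, so $\Ric(g_\X)-3g_\X=O(\tau^4)$. The $(0,i)$ components of this tensor are odd in $\tau$, hence they are $O(\tau^5)$.

The Yang--Mills equation is conformally invariant. For the metric $-d\tau^2+\gamma_\tau$ it holds modulo $O(\tau^2)$, by the choice of $A_\tau$ and the identity $d_A^*d_A^*\Phi=0$. In our frames it therefore holds modulo $O(\tau^5)$. Finally the magnetic field is $O(\tau^2)$ and the electric field is $O(\tau^3)$. So the energy-momentum tensor is $O(\tau^4)$ and its $(0,i)$ components are $O(\tau^5)$.

The construction thus applies and gives a solution of (\ref{EM}) with limit $(\gamma,A)$. This completes the proof of Theorem \ref{th2}.\hfill$\square$

\end{document}
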